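\documentclass[12pt,a4paper,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\roman{enumi})}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\calP}{\mathcal P}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}

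\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Flexible stability and Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Becker and Lubotzky proved that an infinite sofic (resp.\ hyperlinear)
group with Property (T) is not stable in permutations (resp.\ in the
normalized Hilbert--Schmidt metric). They suggested that stability might
be restored by letting the degree $n$ grow by $o(n)$. We show that no
amount of growth $r(n)=o(n)$ which is fixed in advance is ever enough.

Our main result is that this is best possible. Cocompact lattices in
simple groups of rank at least $3$ over non-archimedean local fields with
large residue field are flexibly stable in both metrics. So are cocompact
lattices in $\SL_d(F)$ for large $d$ and every non-archimedean local field
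$F$, and the groups $\SL_d(\FF_q[t])$ for $d\geq4$ and large $q$. The
correction is linear in the defect, which is the optimal rate. Thus these
infinite linear Kazhdan groups are flexibly stable, but not stable.
\end{abstract}

\maketitle

\section{Introduction}

We consider two families $\calG=(G_n)_{n=1}^\infty$ of groups:
\begin{enumerate}
\item $\calG=\calP$, where $G_n=\Sym(n)$, realized by permutation matrices;
\item $\calG=\HS$, where $G_n=\U(n)$.
\end{enumerate}
Write $\|T\|=\Tr(T^*T)^{1/2}$ for the \emph{unnormalized} Frobenius norm
and $\|T\|_\infty$ for the operator norm. Then $\frac1n\|A-B\|^2$ is twice
the normalized Hamming distance in the first case, and the square of the
normalized Hilbert--Schmidt distance in the second. For $n\leq m$ we embed
$G_n$ in $G_m$ by $A\mapsto A\oplus I$. This allows us to compare elements
of different degrees.

Fix a finite set $S$, the free group $\FF$ on $S$, and an epimorphism
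$\pi:\FF\to\Gamma$. Functions $f:S\to G_n$ are identified with
homomorphisms $\FF\to G_n$, and we put
\[
\dist(f,g)=\sum_{s\in S}\|f(s)-g(s)\|^2 .
\]

\begin{defn}
~
\begin{enumerate}
\item A \emph{$\calG$-challenge} for $\Gamma$ is a sequence
$f_k:S\to G_{n_k}$ such that $\|f_k(w)-I\|^2/n_k\to0$ for all
$w\in\Ker\pi$.
\item A \emph{flexible solution} of it is a sequence of homomorphisms
$g_k:\Gamma\to G_{m_k}$ such that $m_k\geq n_k$, $m_k/n_k\to1$ and
$\dist(f_k,g_k)/n_k\to0$. A \emph{local} flexible solution is defined in the
same way, except that the $g_k$ are functions on $S$, and for each
$w\in\Ker\pi$ we require $g_k(w)=I$ only for large $k$.
\item Such a solution has \emph{padding} $r:\NN\to\NN\cup\{0\}$ if
$m_k\leq n_k+r(n_k)$ for all $k$.
\item $\Gamma$ is \emph{flexibly $\calG$-stable} if all its
$\calG$-challenges have flexible solutions, and \emph{$\calG$-stable} if
they all have solutions with padding $0$.
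\end{enumerate}
\end{defn}

The group $\Gamma$ is \emph{sofic} (resp.\ \emph{hyperlinear}) if it has a
$\calP$-challenge (resp.\ an $\HS$-challenge) with
$\liminf_k\|f_k(w)-I\|^2/n_k>0$ for all $w\notin\Ker\pi$.

The main theorem of Becker and Lubotzky \cite{BL} says that an infinite
sofic (resp.\ hyperlinear) group with Property (T) is not $\calP$-stable
(resp.\ $\HS$-stable). Fournier-Facio, Gerasimova and Spaas \cite{FGS}
strengthened this by excluding local solutions. These are the case $r=0$ of
the following theorem, which is proved by refining their arguments.

\begin{thm}\label{thm:lower}
Let $\Gamma$ be infinite with Property (T), and let $r(n)=o(n)$. If $\Gamma$
is sofic (resp.\ hyperlinear), then it has a $\calP$-challenge (resp.\ an
$\HS$-challenge) which has no solution with padding $r$, not even a local
one.
\end{thm}

The natural next question is whether one challenge can defeat all functions
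$r$ at once, that is, whether such groups are never flexibly stable.
Flexible stability was introduced in \cite[\S4.4]{BL} in the hope that the
answer is negative. It has since been proved for surface groups in
permutations \cite{LLM}, and obstructions to it were found in \cite{ISW}.
For higher rank lattices, its consequences were studied in
\cite{BB,Do,DV,GT}, and a variant for uniform almost-actions of
$\SL_d(\ZZ)$ was proved in \cite{BC}. As far as we know, however, no
infinite residually finite group with Property (T) was known to be flexibly
stable in either metric. Nor was any group known to be flexibly stable but
not stable in either metric. For the operator norm, such a group was found
recently by Lubotzky and Salomon \cite{LS}.

We answer the question in a quantitative form. Given a finite presentation
$\Gamma=\langle S\mid\mathcal R\rangle$, the \emph{defect} of $f:S\to G_n$
is $\df(f)=\sum_{w\in\mathcal R}\|f(w)-I\|^2$.

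\begin{defn}\label{def:linear}
A finitely presented group $\Gamma$ is \emph{linearly flexibly
$\calG$-stable} if there is $C$ such that for every $n$ and every
$f:S\to G_n$ there is a homomorphism $g:\Gamma\to G_m$ with
\[
n\leq m\leq n+C\df(f)\qquad\text{and}\qquad\dist(f,g)\leq C\df(f).
\]
\end{defn}

By bi-invariance, $\|f(w)-I\|^2\leq C_w\df(f)$ for each $w\in\Ker\pi$. Hence
this property does not depend on the presentation. It clearly implies
flexible $\calG$-stability. In our main theorem, $F$ is a non-archimedean
local field whose residue field has $q$ elements.

\begin{thm}\label{thm:main}
The following groups are linearly flexibly $\calP$-stable and linearly
flexibly $\HS$-stable.
\begin{enumerate}
\item Cocompact lattices in $\mathbf G(F)$, where $\mathbf G$ is a simply
connected absolutely almost simple $F$-group of $F$-rank at least $3$, and
$q$ is large enough in terms of $\dim\mathbf G$.
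\item Cocompact lattices in $\SL_d(F)$, $d\geq4$, for all but finitely many
pairs $(d,q)$.
\item $\SL_d(\FF_q[t])$, where $d\geq4$ and $q$ is large enough in terms of
$d$.
\end{enumerate}
\end{thm}

These groups are infinite, residually finite and have Property (T). So they
are neither $\calP$-stable nor $\HS$-stable, and the quantifiers in Theorem
\ref{thm:lower} cannot be exchanged. Both bounds of Definition
\ref{def:linear} are optimal for them (see \S\ref{sec:optimal}).

Theorem \ref{thm:main} follows from two results. The first concerns
\emph{$(R,\lambda)$-complexes} (Definition \ref{def:complex}). These are
finite $3$-dimensional complexes with spectral expansion $\lambda$ whose
vertex links are symmetric and simply connected, with bounds given by $R$.

\begin{thm}\label{thm:complex}
For every $R\in\NN$ there is $\lambda(R)>0$ such that the fundamental group
of every $(R,\lambda(R))$-complex is linearly flexibly $\HS$-stable.
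\end{thm}

\begin{thm}\label{thm:transfer}
Let $\Gamma$ be a finitely presented group with Property (T).
\begin{enumerate}
\item If a finite-index subgroup of $\Gamma$ is linearly flexibly
$\HS$-stable, then so is $\Gamma$.
\item If $\Gamma$ is linearly flexibly $\HS$-stable, then it is linearly
flexibly $\calP$-stable.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:examples}, each of the groups has a finite-index
subgroup which is the fundamental group of an $(R,\lambda(R))$-complex for
some $R$. In particular it is finitely presented. Being a lattice in a
simple group of rank at least $2$, it has Property (T) \cite{BHV}. Apply
Theorem \ref{thm:complex} and then both parts of Theorem
\ref{thm:transfer}.
\end{proof}

Theorem \ref{thm:complex} is a non-linear version of Garland's vanishing
theorem for $H^2$ \cite{Ga}, and it starts in the same dimension. Its closest
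predecessors are the theorem of De Chiffre, Glebsky, Lubotzky and Thom
\cite{DGLT}, which derives from Garland's theorem a correction when
$\df(f)$ itself is small, and the results of \cite{DM,DD} on non-abelian
cocycles with the discrete metric on the coefficients. Here only $\df(f)/n$
is small. The relation between permutation stability and high-dimensional
expansion is developed in \cite{CL}.

Several tools in the proof are borrowed. Random cones come from
\cite{Gr,LMM}, and cutting a spectrum at a random point is a device of
Connes \cite{Co}. Looking for the corrected representation inside a space
of vector-valued functions is in the spirit of \cite{GH}. Improving almost
invariant objects by means of a spectral gap is the theme of \cite{Ku,ALT}.

Theorems \ref{thm:lower}, \ref{thm:complex} and \ref{thm:transfer} are proved
in Sections \ref{sec:lower}, \ref{sec:complex} and \ref{sec:transfer}.
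Section \ref{sec:remarks} discusses optimality and the cases that remain
open. The appendix constructs the complexes.

\section{The proof of Theorem \ref{thm:lower}}\label{sec:lower}

If $\Gamma$ has Property (T), then there is $\kappa>0$ such that every
vector $\xi$ in a unitary representation of $\Gamma$ satisfies
\begin{equation}\label{eq:T}
\kappa\|\xi-\xi^\Gamma\|^2\leq\sum_{s\in S}\|s\xi-\xi\|^2 .
\end{equation}
Here $\xi^\Gamma$ is the orthogonal projection of $\xi$ to the invariant
vectors. It lies in the closed convex hull of $\Gamma\xi$ (see \cite{BHV}).
The case $j=1$ of the next proposition is the construction of \cite{BL}.

\begin{prop}\label{prop:cut}
Let $\Gamma$ satisfy \eqref{eq:T}. Let $\alpha:\Gamma\to G_N$ be a
transitive action if $\calG=\calP$, or an irreducible representation if
$\calG=\HS$. Let $1\leq j<N$ and $n=N-j$. Then there is $f:S\to G_n$ such
that
\begin{enumerate}
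\item $\|f(w)-\alpha(w)\|^2\leq8j|w|^2$ for every word $w$, where $|w|$ is
its length;
\item $\dist(f,g)\geq\kappa n/4-8j|S|$ for every homomorphism
$g:\Gamma\to G_m$ with $n\leq m<N$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ be the span of $e_{n+1},\dots,e_N$. For $s\in S$ choose
$u_s\in G_N$ which agrees with $\alpha(s)^{-1}$ on $\alpha(s)E$ and is the
identity on $(E+\alpha(s)E)^\perp$. Then $f(s)=u_s\alpha(s)$ lies in $G_n$,
and $\|u_s-I\|^2\leq8j$. This gives (i).

Let $g$ be as in (ii) and let $\iota:\CC^m\to\CC^N$ be the inclusion. Apply
\eqref{eq:T} to $\iota\in\Hom(\CC^m,\CC^N)$. We get an intertwiner $h$ from
$g$ to $\alpha$ with
\[
\kappa\|\iota-h\|^2\leq\dist(\alpha,g)\leq2\dist(f,g)+16j|S| .
\]
It remains to show that $\|\iota-h\|^2\geq m/2$. If $\alpha$ is irreducible,
then $h=0$. In the permutation case, the $g$-stabilizer of a point $i$ has
index less than $N$, so it does not fix $i$ under $\alpha$. It does fix
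$he_i$. Hence the $i$-th coordinate of $he_i$ equals some other coordinate,
and $\|e_i-he_i\|^2\geq\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Suppose that every challenge has a local solution with padding $r$. Apply
this to a challenge witnessing soficity or hyperlinearity. We get functions
$g_k$ such that, for each $w\in\FF$ and all large $k$, $g_k(w)=I$ if and only
if $w\in\Ker\pi$. The groups $g_k(\FF)$ are residually finite by Malcev's
theorem. As $\Gamma$ is infinite, they have finite quotients $H_k$ with
$|H_k|\to\infty$. Each $w\in\Ker\pi$ is trivial in $H_k$ for large $k$.

By Shalom's theorem \cite{Sh}, finitely many elements of $\Ker\pi$ already
define a group $\Gamma_0$ with Property (T). For large $k$, $H_k$ is a
quotient of $\Gamma_0$. Let $\alpha_k$ be the regular action of $H_k$ if
$\calG=\calP$, and an irreducible representation of $H_k$ of largest degree
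if $\calG=\HS$. Its degree $N_k$ tends to infinity. In the second case this
holds because $|H_k|$ is the sum of the squares of the irreducible degrees,
while $\Gamma_0$ has only finitely many irreducible unitary representations
of each degree \cite{Wa}.

Apply Proposition \ref{prop:cut} to $\Gamma_0$ and $\alpha_k$, with
$j_k=1+\max_{n\leq N_k}r(n)=o(N_k)$. By (i), the resulting functions form a
challenge for $\Gamma$. For large $k$, a local solution with padding $r$
consists of homomorphisms of $\Gamma_0$ of degree less than $N_k$. This
contradicts (ii).
\end{proof}

\section{The proof of Theorem \ref{thm:complex}}\label{sec:complex}

Let $X$ be a finite connected pure $3$-dimensional simplicial complex. We
assume that its vertices are colored by $0,1,2,3$, and that every
tetrahedron has all four colors. Let $V$ be the set of vertices of colors
$0,1$, let $W$ be the set of the others, and let $X_V$, $X_W$ be the graphs
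they span. Write $L_\sigma$ for the link of $\sigma$. For a vertex or an edge
$\sigma$ of $X_V$, put $Y_\sigma=L_\sigma\cap X_W$. For a vertex or an edge
of $X_W$, put $Y_\sigma=L_\sigma\cap X_V$.

Choose a tetrahedron uniformly at random. Let $(v,v')$ be its vertices in
$V$ and $(w,x)$ its vertices in $W$, the two pairs being ordered uniformly
and independently. Expectations refer to this choice. Conditioning on
$\sigma$ makes $Y_\sigma$ a weighted bipartite graph with a probability
measure on its vertices. Let $P_\sigma$ be its random walk operator. For
$A\subset\{0,1,2,3\}$, let $E_A$ be the conditional expectation, on $L^2$ of
the set of tetrahedra, given the face with colors $A$.

\begin{defn}\label{def:complex}
Let $0<\lambda\leq\frac12$. We call $X$ an \emph{$(R,\lambda)$-complex} if
the following hold.
\begin{itemize}
\item[(X1)] $\|E_AE_B-E_{A\cap B}\|_\infty\leq\lambda$ for all $A,B$.
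\item[(X2)] For each vertex $u$, the group $\Aut(L_u)$ of color-preserving
automorphisms of $L_u$ is transitive on triangles.
\item[(X3)] Each $Y_\sigma$ is connected, of diameter at most $R$. For each
vertex $u$, every closed path in $Y_u$ of length at most $2\diam(Y_u)+1$
bounds a van Kampen diagram in $L_u$ with at most $R$ triangles.
\item[(X4)] Each $P_\sigma^R$ has norm at most $R$ as an operator from $L^2$
to $L^\infty$.
\end{itemize}
\end{defn}

The definition is symmetric in $V$ and $W$. A \emph{connection} of rank
$n\geq0$ on a graph assigns to each oriented edge a matrix
$U_{wx}\in\U(n)$, with $U_{xw}=U_{wx}^{-1}$. Its holonomy along a path
$\gamma=(w_0,\dots,w_k)$ is $U_\gamma=U_{w_0w_1}\cdots U_{w_{k-1}w_k}$. For a
connection on $X_W$, put
\[
\eps(U)=\min_g\E\|U_{wx}g_{vx}-g_{vw}\|^2 ,
\]
where the minimum is over all families $g_{vw}\in\U(n)$, indexed by $v\in V$
and $w\in Y_v$. Thus $\eps(U)$ measures how far $U$ is from being trivial on
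the graphs $Y_v$. For connections on $X_V$, $\eps$ is defined symmetrically.
The main step is to pass from one side to the other while decreasing
$\eps$.

\begin{prop}\label{prop:step}
For every $R$ there are $\lambda>0$ and $C$ with the following property. Let
$X$ be an $(R,\lambda)$-complex, let $U$ be a connection of rank $n$ on
$X_W$, and put $\eps=\eps(U)$. Then there are a connection $U'$ of some rank
$m$ on $X_V$ and linear maps $\psi_{vw}:\CC^m\to\CC^n$ such that
$\eps(U')\leq\eps/4$, and each of
\[
|m-n|,\quad\E\|\psi_{vw}^*\psi_{vw}-I\|^2,\quad
\E\|U_{wx}\psi_{vx}-\psi_{vw}\|^2,\quad
\E\|\psi_{vw}U'_{vv'}-\psi_{v'w}\|^2
\]
is at most $C\eps$.
\end{prop}

The new fiber over $v$ will be a space of almost parallel sections of $U$
over $Y_v$. We compare the fibers over $v$ and $v'$ by restricting sections
to $Y_{vv'}$, and show that restriction is unitary up to an error much
smaller than $\eps$.

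Until the proposition is proved, $C$ denotes constants which depend only on
$R$, and $C_\theta$ denotes constants which depend only on $R$ and on a
parameter $\theta$. In particular, they do not depend on $n$ or $\lambda$.

\subsection{Sampling and cones}

Let $\Phi$ be a function with values in a Hilbert space. In each line below,
$\sim$ means that the difference of the two sides has mean square norm at
most $\lambda^2\E\|\Phi\|^2$.
\begin{align}
\E[\Phi(v,w)\mid v,v']&\sim\E[\Phi(v,w)\mid v],\tag{S1}\\
\E[\Phi(v,w,x)\mid v,v',w]&\sim\E[\Phi(v,w,x)\mid v,w],\tag{S2}\\
\E[\Phi(v,v',w)\mid v,w,x]&\sim\E[\Phi(v,v',w)\mid v,w],\tag{S3}\\
\E[\Phi(v',w,x)\mid v,w]&\sim\E[\Phi(v',w,x)\mid\col v,w],\tag{S4}\\
\E[\Phi(v,w)\mid v,x]&\sim\E[\Phi(v,w)\mid v,\col x].\tag{S5}
\end{align}
Here $\col$ is the color. Each line follows from (X1) after conditioning on
the two orderings. The operators in (X1) commute with multiplication by
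functions of the face with colors $A\cap B$, so (X1) also holds
conditionally on that face. Hence the Hilbert space may depend on $v$,
except in (S4). For the same reason, the random walks on $Y_\sigma$, $X_V$
and $X_W$ have second largest eigenvalue at most $\lambda\leq\frac12$.

A random object in $L_v$, such as a path or a list of paths, is
\emph{spread} if its law given $v$ is $\Aut(L_v)$-invariant. By (X2), this
group has two orbits on the possible values of $(v',w,x)$, each of
probability $\frac12$. So if $(z,y,y')$ is spread, where $(y,y')$ is an edge
of $Y_{vz}$, then
\begin{equation}\label{eq:spread}
\E\,\Phi(v,z,y,y')\leq2\,\E\,\Phi(v,v',w,x)\qquad\text{for all }\Phi\geq0 .
\end{equation}
The same holds for spread vertices and edges of $Y_v$. It also holds for the
$i$-th edge of a spread path of random length, if missing edges contribute
$0$.

\begin{lem}\label{lem:cone}
On an extension of the probability space there is a random \emph{cone},
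consisting of a vertex $o\in Y_v$ and paths $\gamma_y$ in $Y_v$ from $o$ to
each $y\in Y_v$, which is independent of $(w,x)$ given $v$ and has the
following property. Up to backtracking,
\begin{equation}\label{eq:lasso}
\gamma_w\cdot(w,x)\cdot\gamma_x^{-1}=\prod_{i=1}^k\tau_i\beta_i\tau_i^{-1},
\end{equation}
where $\tau_i$ is a path in $Y_v$, and $\beta_i$ is a closed path in
$Y_{vz_i}$ for some neighbor $z_i\in V$ of $v$. The number $k$ and all the
lengths are at most $C$, and the list
$(\gamma_w,\gamma_x,(\tau_i,\beta_i,z_i)_i)$ is spread.
\end{lem}

\begin{proof}
For each $v$ fix a cone made of shortest paths. For any edge $(w,x)$ of
$Y_v$, (X3) expresses the left side of \eqref{eq:lasso} as a product of at
most $R$ conjugates of triangle boundaries by paths in $L_v$ of length at
most $C$. For each $z\in L_v\cap V$ fix $o_z\in Y_{vz}$, and replace every
edge $(z,y)$ by a shortest path from $o_z$ to $y$ in $Y_{vz}$. This turns the
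boundary of a triangle containing $z$ into a closed path in $Y_{vz}$. We
obtain a decomposition \eqref{eq:lasso}, which we fix for each edge.

Given $v$, choose $a\in\Aut(L_v)$ uniformly and independently of $(w,x)$.
Take the images under $a$ of the fixed cone and of the decomposition fixed
for the edge $a^{-1}(w,x)$. This edge is independent of $a$, so the list is
spread.
\end{proof}

\subsection{Sections of low energy}

Fix $U$ and a family $g$ attaining $\eps=\eps(U)$. Put
\[
h_{vwx}=U_{wx}g_{vx}g_{vw}^{-1},\qquad
c_{vwx}=(h_{vwx}-I)^*(h_{vwx}-I),\qquad
Q_w=\E[c_{vwx}\mid w].
\]
The matrices $c_{vwx}$ and $Q_w$ lie between $0$ and $4I$, and both have
expected trace $\eps$.

For a vertex or an edge $\sigma$ of $X_V$, let
$\calH_\sigma=L^2(Y_\sigma;\CC^n)$. A \emph{field} on $Y_\sigma$ is a linear
map $\xi:\mathcal L\to\calH_\sigma$, where $\mathcal L$ is a
finite-dimensional Hilbert space. We view it as a function
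$w\mapsto\xi(w)\in\Hom(\mathcal L,\CC^n)$, so that
$\|\xi\|^2=\E[\|\xi(w)\|^2\mid\sigma]$. Define
\[
\nabla\xi(w,x)=\xi(w)-U_{wx}\xi(x),\qquad
(\Delta_\sigma\xi)(w)=\E[\nabla\xi(w,x)\mid\sigma,w]+Q_w\xi(w).
\]
Then $\Delta_\sigma$ is a positive operator on $\calH_\sigma$. The
\emph{energy} of $\xi$ is
\[
\calE_\sigma(\xi)=\Tr(\xi^*\Delta_\sigma\xi)
=\E\Big[\tfrac12\|\nabla\xi(w,x)\|^2+\|Q_w^{1/2}\xi(w)\|^2\Bigm|\sigma\Big].
\]
The potential $Q$ keeps sections of low energy away from the curvature of
$U$. This is needed in Lemma \ref{lem:onto}.

\begin{lem}\label{lem:sup}
If $\xi\in\calH_\sigma$ lies in the spectral subspace of $\Delta_\sigma$ for
$[0,\frac14]$, then $\|\xi(w)\|\leq C\|\xi\|$ for all $w$.
\end{lem}

\begin{proof}
Drop the subscript $\sigma$, and write $|\xi|$ for the function
$w\mapsto\|\xi(w)\|$. Since $\|(I+Q_w)^{-1}\|_\infty\leq1$, we have
$|\xi|\leq P|\xi|+|\Delta\xi|$. Apply this to each $\Delta^j\xi$. As
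$\Delta^j\xi\to0$, we get $|\xi|\leq\sum_{j\geq0}P|\Delta^j\xi|$. Iterating,
\[
|\xi|\leq\sum_{j_1,\dots,j_R\geq0}P^R|\Delta^{j_1+\dots+j_R}\xi|
\leq R\,(4/3)^R\|\xi\|
\]
by (X4).
\end{proof}

Let $0<\theta_0\leq\frac14$, to be fixed in Lemma \ref{lem:count}. Let
$K_v\subset\calH_v$ be the spectral subspace of $\Delta_v$ for
$[0,\theta_0]$, and let $D_v=\Delta_v|_{K_v}$. Denote the inclusion of $K_v$,
viewed as a field, by $\varphi_v$, and its values by
$\varphi_{vw}:K_v\to\CC^n$. Put $\rho_{vw}=\varphi_{vw}^*\varphi_{vw}$. Then
$\E[\rho_{vw}\mid v]=I$, and $\|\varphi_{vw}\|_\infty\leq C$ by Lemma
\ref{lem:sup}.

\begin{lem}\label{lem:product}
Let $\sigma$ be $v$ or $\{v,v'\}$. Let $J:K_v\to\calH_\sigma$ be the
restriction map, and put $e=\Delta_\sigma J-JD_v$. Every field $\xi$ on
$Y_\sigma$ satisfies
\[
\E\big[\|\varphi_{vw}^*\xi(w)-J^*\xi\|^2\mid\sigma\big]
\leq C\calE_\sigma(\xi)+C\,\E\big[\|e(w)^*\xi(w)\|^2\mid\sigma\big],
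\]
where $C$ does not depend on $\theta_0$.
\end{lem}

\begin{proof}
The function $a(w)=\varphi_{vw}^*\xi(w)$ has mean $J^*\xi$, and
\[
a(w)-a(x)=\nabla\varphi_v(w,x)^*\xi(w)+(U_{wx}\varphi_{vx})^*\nabla\xi(w,x).
\]
We have $\E[\nabla\varphi_v(w,x)\mid\sigma,w]
=\varphi_{vw}D_v+e(w)-Q_w\varphi_{vw}$. So averaging over $x$ gives
\[
\big((I-P_\sigma-D_v)a\big)(w)=e(w)^*\xi(w)-\varphi_{vw}^*Q_w\xi(w)
+\E\big[(U_{wx}\varphi_{vx})^*\nabla\xi(w,x)\mid\sigma,w\big].
\]
The last two terms have mean square norm at most $C\calE_\sigma(\xi)$. The
self-adjoint operator $I-P_\sigma-D_v$ preserves the functions of mean zero,
and on them it is at least $\frac12-\theta_0\geq\frac14$. The claim follows.
\end{proof}

\begin{lem}\label{lem:count}
For a suitable $\theta_0$, depending only on $R$,
\[
\E[(\rho_{vw}-I)^2\mid v]\leq CD_v,\qquad
\E\Tr D_v\leq3\eps,\qquad\E|\dim K_v-n|\leq C\eps .
\]
\end{lem}

\begin{proof}
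Apply Lemma \ref{lem:product} with $\sigma=v$ to a vector $\xi\in K_v$. Here
$e=0$, and we get the first inequality with a constant $C_1$ independent of
$\theta_0$. Fix $\theta_0=\min(\frac14,\frac1{2C_1})$.

The field $w\mapsto g_{vw}$ is an isometry $\CC^n\to\calH_v$. Its energy
$\eps_v$ satisfies $\E\eps_v=\frac32\eps$. By the variational principle, the
$n$ smallest eigenvalues of $\Delta_v$ have sum at most $\eps_v$. With
$k=\dim K_v$, it follows that
\[
\theta_0(n-k)_+\leq\eps_v\qquad\text{and}\qquad
\Tr D_v\leq\eps_v+\theta_0(k-n)_+ .
\]
Since $\rank\rho_{vw}\leq n$, we also have
$(k-n)_+\leq\E[\|\rho_{vw}-I\|^2\mid v]\leq C_1\Tr D_v$. Hence
$\Tr D_v\leq2\eps_v$ and $|k-n|\leq C\eps_v$.
\end{proof}

\subsection{Restriction is almost unitary}

From now on $\sigma=\{v,v'\}$, and $J=J_{vv'}:K_v\to\calH_\sigma$ is the
restriction map. It satisfies $\|J\|_\infty\leq C$ and
$J^*J=\E[\rho_{vw}\mid v,v']$. The field $e=\Delta_\sigma J-JD_v$ is given by
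\[
e(w)=\E[\nabla\varphi_v(w,x)\mid v,v',w]-\E[\nabla\varphi_v(w,x)\mid v,w].
\]
Since $\calE_v(\varphi_v)=\Tr D_v$, (S1), (S2) and Lemma \ref{lem:count} give
\begin{equation}\label{eq:restrict}
\E\|J^*J-I\|^2\leq C\lambda^2\eps,\qquad\E\|e\|^2\leq C\lambda^2\eps .
\end{equation}

Let $0<\theta\leq\theta_0$. For random operators, write $A\approx B$ if
$\E\|A-B\|^2\leq C_\theta\lambda\eps$. This relation is preserved by
multiplication with operators of operator norm at most $C$.

\begin{lem}\label{lem:threshold}
There is $t\in[\theta/2,\theta]$ such that the projections
$\Pi_v=1_{[0,t]}(D_v)$ and $\Pi_\sigma=1_{[0,t]}(\Delta_\sigma)$ satisfy
$\Pi_\sigma J\approx J\Pi_v$.
\end{lem}

\begin{proof}
Choose $t$ uniformly. For $a,b\geq0$, the probability that exactly one of
$a,b$ lies in $[0,t]$ is at most $2|a-b|/\theta$. If $b<\theta/4$, it is
zero unless $|a-b|\geq\theta/4$. In all cases it is therefore at most
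$C_\theta(|a-b|^2+|a-b|\sqrt b)$. Write $J$ as a matrix in eigenbases of
$\Delta_\sigma$ and $D_v$. By Cauchy--Schwarz, the average over $t$ of
$\|\Pi_\sigma J-J\Pi_v\|^2$ is at most
\[
C_\theta\big(\|e\|^2+\|e\|\cdot\|JD_v^{1/2}\|\big).
\]
This has expectation at most $C_\theta\lambda\eps$, by \eqref{eq:restrict}
and Lemma \ref{lem:count}.
\end{proof}

Fix such a $t$. Consider $M=\Pi_\sigma JJ^*\Pi_\sigma$ as an operator on the
range of $\Pi_\sigma$, and let $\mathcal L_{vv'}$ be its spectral subspace
for $[0,\theta]$. This consists of sections of low energy over $Y_\sigma$
which are almost orthogonal to the restrictions from $K_v$. The next lemma
says that there are very few of them.

\begin{lem}\label{lem:onto}
If $\theta$ is small enough in terms of $R$, then
$N:=\E\dim\mathcal L_{vv'}\leq C_\theta\lambda^2\eps$.
\end{lem}

\begin{proof}
Let $\zeta$ be the inclusion of $\mathcal L_{vv'}$, viewed as a field on
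$Y_\sigma$. Then
\[
\|\zeta(w)\|_\infty\leq C,\quad\E\|\zeta(w)\|^2=N,\quad
\E\,\calE_\sigma(\zeta)\leq\theta N,\quad\E\|J^*\zeta\|^2\leq\theta N .
\]
So Lemma \ref{lem:product} and \eqref{eq:restrict} give
\begin{equation}\label{eq:orth}
\E\|\varphi_{vw}^*\zeta(w)\|^2\leq C(\theta N+\lambda^2\eps).
\end{equation}
We shall use $\zeta$ to build a field of low energy on all of $Y_v$, and
play it against \eqref{eq:orth}. Put
\[
\omega_{vw}=\E[\zeta(w)\zeta(w)^*\mid v,w],\qquad
|B|_w=\|B\omega_{vw}^{1/2}\|,\qquad
\delta=\theta N+\lambda\sqrt{N\eps}.
\]
The seminorm $|\cdot|_w$ on $n\times n$ matrices depends also on $v$. It is
invariant under left multiplication by unitaries. Note that
\begin{equation}\label{eq:omega}
\E\Tr\omega_{vw}=N,\qquad
\E\|\omega_{vw}\|^2\leq\E\|\zeta(w)\zeta(w)^*\|^2\leq CN,\qquad
\E|Q_w^{1/2}|_w^2\leq\theta N .
\end{equation}

\emph{Step 1: transport.} Let $\gamma$ be a spread path in $Y_v$ from $y$ to
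$y'$, of length at most $C$. Let $B$ be a random matrix, which may depend on
$\gamma$, with $\|B\|_\infty\leq2$ and $\E\|B\|^2\leq C\eps$. We claim that
\begin{equation}\label{eq:transport}
\E|B|_y^2\leq C\,\E|BU_\gamma|_{y'}^2+C\delta .
\end{equation}
To see this, start from
\[
\zeta(w)\zeta(w)^*\leq2U_{wx}\zeta(x)\zeta(x)^*U_{xw}
+2\nabla\zeta(w,x)\nabla\zeta(w,x)^*,
\]
and condition on $(v,w,x)$. By (S3) and \eqref{eq:omega},
\[
\omega_{vw}\leq2U_{wx}\omega_{vx}U_{xw}+A_{vwx}+Z_{vwx},
\]
where $A_{vwx}\geq0$, $\E\Tr A_{vwx}\leq4\theta N$, and $Z_{vwx}$ is
self-adjoint with $\E\|Z_{vwx}\|^2\leq C\lambda^2N$. Hence, on every edge of
$Y_v$,
\[
|B|_w^2\leq2|BU_{wx}|_x^2+4\Tr A_{vwx}+2\|B\|\,\|Z_{vwx}\| .
\]
Iterate this along $\gamma$, noting that $BU_{wx}$ has the same Frobenius
and operator norms as $B$. Taking expectations, and using \eqref{eq:spread}
and Cauchy--Schwarz, gives \eqref{eq:transport}.

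\emph{Step 2: holonomy.} We have
$\E[c_{v'wx}\mid\col v,w]\leq2Q_w$ and $\E\|c_{v'wx}\|^2\leq4\eps$. So (S4)
and \eqref{eq:omega} give
\begin{equation}\label{eq:triangle}
\E|h_{v'wx}-I|_w^2=\E\Tr(c_{v'wx}\omega_{vw})
\leq2\E\Tr(Q_w\omega_{vw})+C\lambda\sqrt{N\eps}\leq C\delta .
\end{equation}
Let $\beta=(y_0,\dots,y_l)$ be a closed path in $Y_{vz}$, and let $U_j$ be the
holonomy along its first $j$ edges. Then
\[
U_{j+1}g_{zy_{j+1}}=\big(U_jh_{zy_jy_{j+1}}U_j^{-1}\big)\,U_jg_{zy_j}.
\]
So $U_\beta$ is the product of the matrices $U_jh_{zy_jy_{j+1}}U_j^{-1}$, in
decreasing order of $j$.

Now take the cone of Lemma \ref{lem:cone}. By the above,
$U_{\gamma_w}U_{wx}U_{\gamma_x}^{-1}$ is a product of at most $C$ unitaries
of the form $U_\tau h_{zyy'}U_\tau^{-1}$. Here $\tau$ is a path from $o$ to
$y$ of length at most $C$, and $(\tau,z,y,y')$ is spread. Apply
\eqref{eq:transport} along $\tau$ to $B=U_\tau(h_{zyy'}-I)U_\tau^{-1}$, which
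satisfies $\E\|B\|^2\leq2\eps$. By \eqref{eq:spread} and
\eqref{eq:triangle}, we get $\E|B|_o^2\leq C\delta$. For unitaries $a,b$ we
have $|ab-I|_o\leq|a-I|_o+|b-I|_o$. Therefore
\begin{equation}\label{eq:holonomy}
\E|U_{\gamma_w}U_{wx}U_{\gamma_x}^{-1}-I|_o^2\leq C\delta .
\end{equation}

\emph{Step 3: a field on $Y_v$.} Put
$\xi(y)=U_{\gamma_y}^{-1}\omega_{vo}^{1/2}$. This field depends only on $v$
and the cone, and $\E\|\xi\|^2=\E\Tr\omega_{vo}\leq2N$. Inequality
\eqref{eq:holonomy} says that $\E\|\nabla\xi(w,x)\|^2\leq C\delta$. By
\eqref{eq:transport} along $\gamma_w$,
\[
\E\|Q_w^{1/2}\xi(w)\|^2=\E|Q_w^{1/2}U_{\gamma_w}^{-1}|_o^2
\leq C\,\E|Q_w^{1/2}|_w^2+C\delta\leq C\delta .
\]
The cone is independent of $(w,x)$ given $v$, so
$\E\,\calE_v(\xi)\leq C\delta$. Projecting to $K_v$ and to its orthogonal
complement, we can write
\begin{equation}\label{eq:split}
\xi=\varphi_vb+\xi',\qquad\E\|b\|^2\leq2N,\qquad
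\E\|\xi'\|^2\leq\theta_0^{-1}\E\,\calE_v(\xi)\leq C\delta .
\end{equation}

\emph{Step 4: conclusion.} Let $p_{vw}$ be the spectral projection of
$\varphi_{vw}\varphi_{vw}^*$ for $[0,\sqrt\theta]$. As
$\sqrt\theta\leq\frac12$,
\[
\|p_{vw}\|^2\leq4\|\varphi_{vw}\varphi_{vw}^*-I\|^2
=4\big(\|\rho_{vw}-I\|^2+n-\dim K_v\big).
\]
So $\E\|p_{vw}\|^2\leq C\eps$ by Lemma \ref{lem:count}. Also
$\|p_{vw}\varphi_{vw}\|_\infty^2\leq\sqrt\theta$. Apply \eqref{eq:transport}
along $\gamma_w^{-1}$, and then \eqref{eq:split}:
\[
\E|p_{vw}|_w^2\leq C\,\E\|p_{vw}\xi(w)\|^2+C\delta
\leq C\sqrt\theta N+C\delta .
\]
Finally, $I\leq p_{vw}+\theta^{-1/2}\varphi_{vw}\varphi_{vw}^*$. Together with
\eqref{eq:orth}, this gives
\[
N\leq\E|p_{vw}|_w^2+\theta^{-1/2}\E\|\varphi_{vw}^*\zeta(w)\|^2
\leq C\sqrt\theta N+C\lambda\sqrt{N\eps}+C\theta^{-1/2}\lambda^2\eps .
\]
If $C\sqrt\theta\leq\frac12$, it follows that $N\leq C_\theta\lambda^2\eps$.
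\end{proof}

\subsection{The new connection}

We use the following fact. Let $\psi:\CC^m\to\CC^n$ be linear, and pad it
with zeros to a square matrix of size $\max(m,n)$. Since
$(1-s)^2\leq(1-s^2)^2$ for $s\geq0$, the unitary factor $u$ in a polar
decomposition of this matrix satisfies
\begin{equation}\label{eq:polar}
\|u-\psi\|^2\leq\|\psi^*\psi-I_m\|^2+|m-n| .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:step}]
\emph{Construction.} Put $\Theta=\Theta_{vv'}=\Pi_\sigma J\Pi_v$. By Lemma
\ref{lem:threshold}, $\Theta\approx J\Pi_v\approx\Pi_\sigma J$. Hence
$\Theta^*\Theta\approx\Pi_v$ by \eqref{eq:restrict}, and
$\Theta\Theta^*\approx M$. It follows that $M^2\approx M$. Looking at the
eigenvalues of $M$, we see that
\[
\|\Pi_\sigma-M\|^2\leq\dim\mathcal L_{vv'}+\theta^{-2}\|M-M^2\|^2 .
\]
So $\Theta\Theta^*\approx\Pi_\sigma$ by Lemma \ref{lem:onto}.

Let $K'_v$ be the range of $\Pi_v$, and put $m_v=\dim K'_v$. The operator
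$T_{vv'}=\Theta_{vv'}^*\Theta_{v'v}$ maps $K'_{v'}$ to $K'_v$, and
\begin{equation}\label{eq:Tvv}
T_{v'v}=T_{vv'}^*,\qquad T_{vv'}^*T_{vv'}\approx\Pi_{v'},\qquad
\varphi_{vw}T_{vv'}\approx\varphi_{v'w}\Pi_{v'} .
\end{equation}
The last relation is a restatement of
$J_{vv'}T_{vv'}\approx\Theta_{vv'}\Theta_{vv'}^*\Theta_{v'v}
\approx\Theta_{v'v}\approx J_{v'v}\Pi_{v'}$.

By comparing ranks,
$m_{v'}-m_v\leq\|T_{vv'}^*T_{vv'}-\Pi_{v'}\|^2$. The spectral gap of $X_V$
gives $\Pr(v\in A,\,v'\notin A)\geq\frac14\Pr(v\in A)$ whenever
$\Pr(v\in A)\leq\frac12$. Let the integer $m$ be a median of $m_v$. Summing
over the sets $\{m_v>j\}$ for $j\geq m$, and $\{m_v<j\}$ for $j\leq m$, we
get
\[
\E|m_v-m|\leq4\,\E|m_v-m_{v'}|\leq C_\theta\lambda\eps .
\]
Also $0\leq\dim K_v-m_v\leq2\theta^{-1}\Tr D_v$. So
$|m-n|\leq C_\theta\eps$ by Lemma \ref{lem:count}.

Choose a partial isometry $\iota_v:\CC^m\to K'_v$ of rank $\min(m,m_v)$. Then
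$\iota_v^*\iota_v\approx I$ and $\iota_v\iota_v^*\approx\Pi_v$. Let $U'_{vv'}$
be a unitary polar factor of $\iota_v^*T_{vv'}\iota_{v'}$, chosen so that
$U'_{v'v}=(U'_{vv'})^{-1}$. Put $\psi_{vw}=\varphi_{vw}\iota_v$. By
\eqref{eq:polar} and \eqref{eq:Tvv},
$U'_{vv'}\approx\iota_v^*T_{vv'}\iota_{v'}$, and so
\begin{equation}\label{eq:parallel}
\psi_{vw}U'_{vv'}\approx\psi_{v'w}.
\end{equation}
Moreover, $\E\|U_{wx}\psi_{vx}-\psi_{vw}\|^2\leq2\E\Tr D_v\leq6\eps$, and
\[
B_{vw}:=I-\psi_{vw}^*\psi_{vw}\ \approx\
\tilde B_{vw}:=\iota_v^*(I-\rho_{vw})\iota_v,\qquad
\E\|\tilde B_{vw}\|^2\leq C\eps .
\]
Thus the four quantities in the proposition are at most $C_\theta\eps$.

\emph{The bound on $\eps(U')$.} By \eqref{eq:parallel}, the maps $\psi_{vw}$
trivialize $U'$ over $Y_w$ very accurately, except in the directions in
which they degenerate. We show that these directions are almost orthogonal
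for $w$ and for $x$. By Lemma \ref{lem:count},
\[
\E[\tilde B_{vw}^2\mid v,\col x]
\leq2\iota_v^*\,\E[(I-\rho_{vw})^2\mid v]\,\iota_v
\leq C\iota_v^*D_v\iota_v\leq C\theta I .
\]
As $\|\tilde B_{vw}\|_\infty\leq C$, (S5) now gives
\[
\E\|\tilde B_{vw}\tilde B_{vx}\|^2=\E\Tr(\tilde B_{vw}^2\tilde B_{vx}^2)
\leq C\theta\,\E\|\tilde B_{vx}\|^2+\lambda\,\E\|\tilde B_{vw}^2\|^2
\leq C(\theta+\lambda)\eps .
\]
Hence
\begin{equation}\label{eq:gain}
\E\|B_{vw}B_{vx}\|^2\leq(C\theta+C_\theta\lambda)\eps .
\end{equation}

Let $\beta=(v_0,\dots,v_l)$ be a closed path in $Y_{wx}$. Multiply the
identity
\[
I=B_{v_0w}B_{v_0x}+\psi_{v_0w}^*\psi_{v_0w}+B_{v_0w}\psi_{v_0x}^*\psi_{v_0x}
\]
on the right by $U'_\beta-I$, and telescope along $\beta$ in the last two
terms. This gives
\begin{equation}\label{eq:loop}
\|U'_\beta-I\|\leq2\|B_{v_0w}B_{v_0x}\|
+C\sum_{j<l}\ \sum_{y\in\{w,x\}}
\|\psi_{v_jy}U'_{v_jv_{j+1}}-\psi_{v_{j+1}y}\| .
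\end{equation}
Use Lemma \ref{lem:cone} with $V$ and $W$ exchanged, and put
$g'_{wv}=(U'_{\gamma_v})^{-1}$. By \eqref{eq:lasso},
\[
\|U'_{vv'}g'_{wv'}-g'_{wv}\|\leq\sum_i\|U'_{\beta_i}-I\| .
\]
By \eqref{eq:loop}, \eqref{eq:spread}, \eqref{eq:parallel} and
\eqref{eq:gain}, the right side has mean square at most
$(C\theta+C_\theta\lambda)\eps$. Choosing for each $w$ a cone which is no
worse than average, we obtain
\[
\eps(U')\leq(C\theta+C_\theta\lambda)\eps .
\]
Choose $\theta$ so that Lemma \ref{lem:onto} applies and
$C\theta\leq\frac18$. Then choose $\lambda$ so that
$C_\theta\lambda\leq\frac18$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Let $\lambda(R)$ be given by Proposition \ref{prop:step}, and let
$\Gamma=\pi_1(X)$. Constants may now depend on $X$ and on the presentation.
Call a connection on the whole $1$-skeleton of $X$ \emph{$\eta$-flat} if
$\|U_\gamma-I\|^2\leq\eta$ for all triangle boundaries $\gamma$. Then
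$\|U_\gamma-I\|^2\leq C_\gamma\eta$ for each null-homotopic closed path
$\gamma$.

A connection $U$ on $X_W$ extends to a $C\eps(U)$-flat one. Indeed, put
$U_{wv}=g_{vw}$, and put $U_{vv'}=g_{vw}^{-1}g_{v'w}$ for one chosen
$w\in Y_{vv'}$. Since $Y_{vv'}$ is connected, another choice of $w$ changes
$U_{vv'}$ by at most $C\sqrt{\eps(U)}$. The same holds for $X_V$.

Fix adjacent vertices $v_0\in V$ and $w_0\in W$, and identify the fundamental
groups at these two points along the edge between them. Every closed path at
$w_0$ is homotopic to one in $X_W$. To see this, replace each edge $(v,v')$
by a path $(v,w,v')$, and then each $(w,v,w')$ by a path in $Y_v$. The same
holds for $v_0$ and $X_V$. So we may represent each $s\in S$ by a closed path
in $X_W$ and by one in $X_V$. A connection $U$ on either graph then defines,
by holonomy, a function $f_U$ on $S$. The extension above shows that
$\df(f_U)\leq C\eps(U)$.

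Let $f:S\to\U(n)$. Using a spanning tree, attach to each oriented edge of $X$
a word representing the corresponding element of $\Gamma$, with inverse
words on opposite edges. Evaluating $f$ on these words gives a
$C\df(f)$-flat connection. Its restriction $U^0$ to $X_W$ satisfies
\[
\eps_0:=\eps(U^0)\leq C\df(f),\qquad\dist(f,f_{U^0})\leq C\df(f).
\]

Let $U,U',\psi$ be as in Proposition \ref{prop:step}. Replace $\psi_{vw}$ by
a unitary $u_{vw}$ of size $\max(m,n)$, as in \eqref{eq:polar}. Then $U$,
$U'$ and the matrices $u_{vw}$ on the edges $(w,v)$ form a $C\eps(U)$-flat
connection. Hence $\dist(f_U,uf_{U'}u^{-1})\leq C\eps(U)$, where
$u=u_{v_0w_0}$.

Now apply the proposition repeatedly, alternating between $X_W$ and $X_V$.
We get connections $U^j$ of ranks $n_j$, with $\eps(U^j)\leq4^{-j}\eps_0$ and
$|n_{j+1}-n_j|\leq C4^{-j}\eps_0$. So $m=\max_jn_j$ satisfies
$n\leq m\leq n+C\eps_0$. There are conjugates $f_j:S\to\U(m)$ of the
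functions $f_{U^j}$, with $f_0=f_{U^0}$, such that
$\dist(f_j,f_{j+1})\leq C4^{-j}\eps_0$. They converge to a function $g$ with
$\df(g)=0$ and $\dist(f,g)\leq C\df(f)$.
\end{proof}

\section{The proof of Theorem \ref{thm:transfer}}\label{sec:transfer}

In this section $\eps=\df(f)$, and the constants depend only on the groups
and their presentations. Part (i) uses Property (T) to pass from a dilation
to a flexible correction, as in \cite{ISW,Do}.

\begin{proof}[Proof of Theorem \ref{thm:transfer}(i)]
Let $\Lambda$ be the subgroup, let $\FF_0=\pi^{-1}(\Lambda)$, and let
$f:\FF\to\U(n)$. The group $\FF_0$ is free of finite rank, and $f|_{\FF_0}$
has defect at most $C\eps$ with respect to a finite presentation of
$\Lambda$. So there is $g:\Lambda\to\U(m)$, with $n\leq m\leq n+C\eps$, such
that $\|f(w)-g(w)\|^2\leq C_w\eps$ for $w\in\FF_0$. Regard $f$ as having
degree $m$.

Let $\alpha$ be the representation of $\Gamma$ induced from $g$. It is at
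distance at most $C\eps$ from the representation of $\FF$ induced from
$f|_{\FF_0}$, and the latter contains $f$. So there is an isometry $\iota$
with $\|\alpha(s)\iota-\iota f(s)\|^2\leq C\eps$ for $s\in S$. Apply
\eqref{eq:T} to the projection $p=\iota\iota^*$, with $\Gamma$ acting by
conjugation. We get a self-adjoint $a$ which commutes with $\alpha$ and
satisfies $\|a-p\|^2\leq C\eps$.

The projection $p'=1_{[1/2,\infty)}(a)$ is a nearest projection to $a$. Hence
\[
|\rank p'-m|\leq\|p'-p\|^2\leq4\|a-p\|^2\leq C\eps .
\]
Let $\alpha'$ be the subrepresentation on the range of $p'$, and put
$\psi=p'\iota$. Then $\|\psi^*\psi-I\|^2\leq C\eps$ and
$\|\alpha'(s)\psi-\psi f(s)\|^2\leq C\eps$. With $u$ as in \eqref{eq:polar},
the representation $u^{-1}\alpha'u$ has degree $\max(m,\rank p')$ and is at
distance at most $C\eps$ from $f$.
\end{proof}

For (ii), we recover the points of a set as idempotents of a
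multiplication. A similar idea underlies the perturbation theory of
orthogonal tensor decompositions \cite{AG}.

\begin{proof}[Proof of Theorem \ref{thm:transfer}(ii)]
Let $f:S\to\Sym(n)$. Take $\alpha:\Gamma\to\U(m)$ with
$n\leq m\leq n+C\eps$ and $\dist(f,\alpha)\leq C\eps$, and regard $f$ as
having degree $m$. Let $\mu:\CC^m\otimes\CC^m\to\CC^m$ be coordinatewise
multiplication. The group $\U(m)$ acts on such maps by
$u\cdot\mu=u\mu(u^{-1}\otimes u^{-1})$, and permutations fix $\mu$. For every
matrix $A$,
\[
\|A\mu\|=\|\mu(A\otimes I)\|=\|\mu(I\otimes A)\|=\|A\| .
\]
Hence $\|\alpha(s)\cdot\mu-\mu\|\leq3\|\alpha(s)-f(s)\|$. By \eqref{eq:T},
there is an $\alpha$-invariant $\nu$ such that $d=\nu-\mu$ satisfies
$\|d\|^2\leq C\eps$. As $\nu$ lies in the closed convex hull of the orbit of
$\mu$, it is symmetric and $\|\nu(x,y)\|\leq\|x\|\|y\|$. The group $\Gamma$
acts through $\alpha$ on the set
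\[
\Omega=\{x\in\CC^m:\nu(x,x)=x\}.
\]

Call $i$ \emph{good} if $\|d(e_i,\cdot)\|\leq\frac1{100}$. Since
$\sum_i\|d(e_i,\cdot)\|^2=\|d\|^2$, all but $C\eps$ indices are good. A
vector $e_i+y$ lies in $\Omega$ if and only if
\[
y=(I-2e_ie_i^*)\big(d(e_i,e_i)+2d(e_i,y)+\nu(y,y)\big).
\]
If $i$ is good, the right side is a $\frac12$-Lipschitz function of $y$ on
the ball $\|y\|\leq\frac15$, and has norm at most $\frac1{100}$ at $y=0$. By
the contraction principle, $\Omega$ has exactly one point $x_i$ within
$\frac15$ of $e_i$, and $\|x_i-e_i\|\leq\frac1{50}$. These points are
distinct.

Let $s\in S$. For all but $C\eps$ indices $i$, both $i$ and $j=f(s)i$ are
good and $\|\alpha(s)e_i-e_j\|\leq\frac1{10}$. For such $i$, uniqueness gives
$\alpha(s)x_i=x_j$. So the set $A=\{x_i:i\text{ good}\}$ satisfies
$|\alpha(s)A\,\triangle\,A|\leq C\eps$. Apply \eqref{eq:T} to
$1_A\in\ell^2(\Omega)$, and let $Z$ be the set where
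$(1_A)^\Gamma\geq\frac12$. Then $Z$ is $\Gamma$-invariant, and
$|Z\triangle A|\leq C\eps$.

Add fixed points to $Z$ until it has $m'=\max(m,|Z|)\leq n+C\eps$ elements.
Number them so that each $x_i\in Z$ receives the number $i$. The resulting
action $g:\Gamma\to\Sym(m')$ has $g(s)i=f(s)i$ for all but $C\eps$ points
$i$, as required.
\end{proof}

\section{Remarks and suggestions for further research}\label{sec:remarks}

\subsection{Optimality}\label{sec:optimal}
Every homomorphism $g$ satisfies $\df(f)\leq C\dist(f,g)$, so the bound on
the distance in Theorem \ref{thm:main} is optimal up to a constant. The same
is true of the bound on the degree. Take $j\to\infty$ with $j=o(N)$ in
Proposition \ref{prop:cut}. The resulting challenge has defect $O(j)$, and
every flexible solution eventually adds at least $j$ to the degree.

Theorem \ref{thm:main} also says that, for these groups, the obstruction of
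\cite{BL} is the only one. Every challenge is obtained from genuine actions
or representations by removing a negligible part and perturbing the rest.
When $\df(f)<1/C$, we must have $m=n$, so for these groups the theorem
contains the Frobenius stability of \cite{DGLT}.

\subsection{Central extensions}
For $d\geq4$ and large $p$, Gohla and Thom \cite{GT} construct a lattice in
$\mathrm{PSp}_{2d}(\mathbb Q_p)$ which has a non-sofic central extension,
provided that the lattice satisfies a weak form of flexible
$\calP$-stability. A finite-index subgroup of such a lattice is isomorphic to
a cocompact lattice in $\mathrm{Sp}_{2d}(\mathbb Q_p)$. So Theorems
\ref{thm:main}(i) and \ref{thm:transfer} verify their hypothesis when $p$ is
large in terms of $d$.

\subsection{Other lattices}
Our proof needs small $\lambda$ and four colors. It does not cover small
residue fields in small rank, groups of rank $2$, or lattices in real Lie
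groups. We expect that the condition on $q$ in Theorem \ref{thm:main} can be
removed. The flexible stability of $\SL_d(\ZZ)$, $d\geq3$, is not decided
here.

\appendix
\section{Complexes from buildings}

\begin{prop}\label{prop:examples}
Each group in Theorem \ref{thm:main} has a finite-index subgroup which is
the fundamental group of an $(R,\lambda(R))$-complex, for some $R$.
\end{prop}

All complexes below are pure and colored, with one vertex of each color in
every chamber (maximal simplex). Call a complex \emph{admissible} if each of
its links, including the complex itself, is connected when it has dimension
at least $1$, and simply connected when it has dimension at least $2$.
Spherical buildings and irreducible affine buildings are admissible, by the
Solomon--Tits theorem.

Deleting all vertices of one color preserves admissibility. Indeed, an old
link is obtained from the new one by attaching cones over old links of the
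same dimension as the new one, and van Kampen's theorem applies.

The following lemma is a form of the local-to-global estimates of
\cite{DJ,Op}.

\begin{lem}\label{lem:mixing}
Consider a finite complex with $k$ colors. Suppose that the complex and all
its links of dimension at least $1$ are connected, and that its
$1$-dimensional links have second eigenvalue at most $\eta>0$. Then
$\|E_AE_B-E_{A\cap B}\|_\infty\leq C_k\eta$ for all sets of colors $A,B$.
\end{lem}

\begin{proof}
We may assume that $k\eta\leq\frac12$. Let $p_i$ be the conditional
expectation given all colors except $i$, and let $p_i'=I-p_i$. By
connectivity, $E_A$ is the projection onto the kernel of
$H=\sum_{i\notin A}p'_i$. The hypothesis on eigenvalues says that
$\|p_ip_j-p_i\wedge p_j\|_\infty\leq\eta$. Decomposing the pair $p_i,p_j$
into blocks of dimension at most $2$, we get
\[
\|p_ip_j-p_jp_i\|_\infty\leq2\eta,\qquad
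p'_ip'_j+p'_jp'_i\geq-\eta(p'_i+p'_j).
\]
The second inequality gives $H^2\geq\frac12H$. Let
$T_A=\prod_{i\notin A}p_i$. By the first inequality,
\[
\|T_A-E_A\|_\infty=\|(I-E_A)T_A\|_\infty\leq2\|HT_A\|_\infty\leq C_k\eta ,
\]
and also $\|T_AT_B-T_{A\cap B}\|_\infty\leq C_k\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:examples}]
In each case we give an admissible complex $Z$, with at least four colors,
whose color-preserving automorphism group is transitive on chambers. A
finite-index subgroup of $\Gamma$ will act on $Z$ properly and cocompactly,
preserving colors. By residual finiteness, there is then a finite-index
subgroup $\Lambda$ whose nontrivial elements move every vertex by at least
$4$. So $\Lambda\backslash Z$ is a simplicial complex with the same links of
nonempty simplices as $Z$.

Let $X$ be the subcomplex of $\Lambda\backslash Z$ spanned by four colors.
Then $\pi_1(X)=\Lambda$ by admissibility. Chamber transitivity gives (X2). It
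also shows that a uniform chamber restricts to a uniform tetrahedron of $X$.
The automorphisms of $Y_\sigma$ are transitive on each of its two sides, so
\begin{equation}\label{eq:trace}
\|P_\sigma^R\|_{L^2\to L^\infty}^2\leq2\Tr P_\sigma^{2R}.
\end{equation}

\emph{Case (i).} Let $Z$ be the Bruhat--Tits building, and choose any four
colors. Constants may depend on $D=\dim\mathbf G$. The links of nonempty
simplices are the spherical buildings of reductive groups over $\FF_q$ of
dimension at most $D$ \cite{Ti}. They have at most $Cq^D$ vertices. The
$1$-dimensional links are generalized polygons with all degrees at least
$q+1$, so their second eigenvalue is at most $2q^{-1/2}$ \cite{FH,Ga}. Lemma
\ref{lem:mixing}, applied to $\Lambda\backslash Z$, gives (X1) with
$\lambda=Cq^{-1/2}$. Hence
\[
\Tr P_\sigma^{2D+2}\leq2+Cq^D\lambda^{2D+2}\leq3
\]
for large $q$. By \eqref{eq:trace}, (X4) holds for all $R\geq D+1$.

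The bounds in (X3) depend only on $D$. Otherwise there would be a sequence of
spherical buildings of one Coxeter type along which the relevant diameters,
or the areas of closed paths of bounded length, tend to infinity. Their
ultraproduct is a spherical building of the same type, since the axioms for a
Weyl distance with values in a finite Coxeter group are first order. So it is
admissible. A path or a diagram in the ultraproduct gives one of the same
size in almost every factor, a contradiction. Thus $R$ depends only on $D$,
and $\lambda\leq\lambda(R)$ for large $q$.

\emph{Case (ii).} By (i), we may assume that $d\geq12$. Put
$k=\lfloor d/4\rfloor$, so that $d\leq5k$. The colors of the building form
the cycle $\ZZ/d\ZZ$. Choose four of them with consecutive gaps at least $k$.
Each $Y_\sigma$, and each $1$-dimensional link of $X$, is either complete
bipartite or the inclusion graph of the $a$- and $b$-dimensional subspaces
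of $\FF_q^e$, where $e\leq d$ and $b-a\geq k$. The latter graph has diameter
at most $12$. Its nonzero eigenvalues are $\pm\lambda_j$, for
$0\leq j\leq\min(a,e-b)$, where
\[
\lambda_j^2=q^{j(b-a)}\,
\frac{\binom{b-j}{b-a}_q\binom{e-a-j}{b-a}_q}
{\binom{b}{b-a}_q\binom{e-a}{b-a}_q}\leq q^{-jk},
\]
with multiplicity $\binom ej_q-\binom e{j-1}_q\leq q^{jd}$ \cite{De}. So
$\Tr P_\sigma^{12}\leq4$, which gives (X4) for $R\geq6$. Lemma
\ref{lem:mixing}, applied to $X$, gives (X1) with $\lambda=C_4q^{-k/2}$.

It remains to bound the areas in (X3) by an absolute constant. A vertex link
$L$ is the complex of subspaces of $\FF_q^d$ of three dimensions $a<b<c$,
with gaps at least $k$. Put $\ell=\lfloor k/3\rfloor$, so that
$d\leq25\ell$. Call two $a$-subspaces $A,A'$ \emph{close} if
$\dim(A\cap A')\geq a-\ell$. A \emph{step} between them is a path
$(A,B,A')$ with $\dim B=b$. In what follows, ``bounded'' means bounded by an
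absolute constant.

Two steps with the same ends differ by a diagram of bounded area. This is
because the graph of $b$- and $c$-subspaces containing $A+A'$ has diameter at
most $12$, and lies in the links of both $A$ and $A'$. A quadrilateral of
steps therefore has bounded area: its corners span a space of dimension at
most $a+3\ell\leq b$, so all four steps may be taken through the same $B$.

Given a closed path of bounded length in $L$, choose an $a$-subspace in each
of its vertices. For each of its edges $E\subset E'$, join the two chosen
subspaces by a bounded number of steps inside $E'$. These steps lie in the
star of $E'$. So, at the cost of bounded area, the path may be replaced by a
closed sequence of boundedly many steps.

Fix a full flag $(F_i)$, with $F_i=\FF_q^d$ for $i\geq d$. If $\dim E\geq a$,
let $\tau(E)$ be the $a$-dimensional member of the chain $(E\cap F_i)_i$.
Suppose that $E$ and $E'$ have a common subspace $E''$ of codimension at most
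$\ell$ in both. Then $\tau(E)$ and $\tau(E')$ are close. Indeed, if
$\tau(E)=E\cap F_i$ and $\tau(E')=E'\cap F_{i'}$ with $i\leq i'$, then both
contain $E''\cap F_i$, which has dimension at least $a-\ell$.

Consider the subspaces $\tau(A+F_{j\ell})$, $0\leq j\leq25$, as $A$ runs
through our closed sequence. They equal $A$ for $j=0$ and $F_a$ for $j=25$.
By the last paragraph, they form a bounded grid of quadrilaterals of steps
which contracts the sequence. Thus $R$ is absolute, and
$C_4q^{-k/2}\leq\lambda(R)$ for all but finitely many $(d,q)$.

\emph{Case (iii).} Let $\Gamma_1\leq\SL_d(\FF_q[t])$ be the finite-index
subgroup of matrices which are upper triangular modulo $t$. It is the
stabilizer of a chamber in one half of the twin building of
$\SL_d(\FF_q[t,t^{-1}])$. Let $Z$ be the subcomplex of the other half formed
by the opposite chambers and their faces. Then $\Gamma_1$ acts on $Z$ with
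finite stabilizers, and transitively on chambers.

For a field $K$, let $O_r(K)$ be the flag complex of the proper nonzero
subspaces of $K^{r+1}$ which are transversal to a fixed full flag. We use the
following results of Abramenko \cite[Theorems A and B and their proofs]{Ab};
for the third, see also \cite{AM}.
\begin{itemize}
\item The links of nonempty simplices in $Z$ are joins of complexes
$O_r(\FF_q)$ with $r<d$. The links in $O_r(K)$ are joins of complexes
$O_{r'}(K)$ with $r'\leq r$.
\item $O_r(K)$ is $(r-2)$-connected if $K$ is infinite, or finite and large
in terms of $r$.
\item $Z$ is simply connected if $d\geq4$ and $q$ is large in terms of $d$.
\end{itemize}
So $Z$ is admissible for large $q$. Its vertex links have at most $dq^{d^2}$
vertices. Its $1$-dimensional links are complete bipartite or equal to
$O_2(\FF_q)$. The latter is the incidence graph of the points and the
non-vertical lines of $\FF_q^2$, and has second eigenvalue $q^{-1/2}$. An
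ultraproduct of the complexes $O_r(\FF_q)$, with $q\to\infty$, is $O_r(K)$
for an infinite field $K$. The argument of case (i) now applies with
$D=d^2$.
\end{proof}

\begin{thebibliography}{DGLT}

\bibitem[Ab]{Ab} P.~Abramenko, \emph{Twin buildings and applications to
S-arithmetic groups}, Lecture Notes in Math.\ 1641, Springer, 1996.

\bibitem[AM]{AM} P.~Abramenko and B.~M\"uhlherr, \emph{Pr\'esentations de
certaines BN-paires jumel\'ees comme sommes amalgam\'ees}, C.~R.\ Acad.\
Sci.\ Paris 325 (1997).

\bibitem[ALT]{ALT} V.~Alekseev, J.~Liu and A.~Thom, \emph{Spectral gap,
internality of relative commutants, and non-hyperlinear groups},
arXiv:2609.37761.

\bibitem[AG+]{AG} A.~Anandkumar, R.~Ge, D.~Hsu, S.~Kakade and M.~Telgarsky,
\emph{Tensor decompositions for learning latent variable models}, J.\ Mach.\
Learn.\ Res.\ 15 (2014).

\bibitem[BC]{BC} O.~Becker and M.~Chapman, \emph{Stability of approximate
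group actions: uniform and probabilistic}, J.\ Eur.\ Math.\ Soc.\ 25 (2023).

\bibitem[BL]{BL} O.~Becker and A.~Lubotzky, \emph{Group stability and
Property (T)}, J.\ Funct.\ Anal.\ 278 (2020), 108298.

\bibitem[BHV]{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's
Property (T)}, Cambridge Univ.\ Press, 2008.

\bibitem[BB]{BB} L.~Bowen and P.~Burton, \emph{Flexible stability and
nonsoficity}, Trans.\ Amer.\ Math.\ Soc.\ 373 (2020).

\bibitem[CL]{CL} M.~Chapman and A.~Lubotzky, \emph{Stability of
homomorphisms, coverings and cocycles I, II}, Eur.\ J.\ Math.\ 11 (2025) and
Adv.\ Math.\ 463 (2025).

\bibitem[Co]{Co} A.~Connes, \emph{Classification of injective factors}, Ann.\
of Math.\ 104 (1976).

\bibitem[DGLT]{DGLT} M.~De Chiffre, L.~Glebsky, A.~Lubotzky and A.~Thom,
\emph{Stability, cohomology vanishing, and nonapproximable groups}, Forum
Math.\ Sigma 8 (2020).

\bibitem[De]{De} P.~Delsarte, \emph{Association schemes and $t$-designs in
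regular semilattices}, J.\ Combin.\ Theory Ser.\ A 20 (1976).

\bibitem[DD]{DD} Y.~Dikstein and I.~Dinur, \emph{Coboundary and cosystolic
expansion without dependence on dimension or degree}, APPROX/RANDOM 2024.

\bibitem[DM]{DM} I.~Dinur and R.~Meshulam, \emph{Near coverings and
cosystolic expansion}, Arch.\ Math.\ 118 (2022).

\bibitem[Do]{Do} A.~Dogon, \emph{Flexible Hilbert--Schmidt stability versus
hyperlinearity for property (T) groups}, Math.\ Z.\ 305 (2023).

\bibitem[DV]{DV} A.~Dogon and I.~Vigdorovich, \emph{Hyperlinearity, stability
and asymptotic spectral gap of higher rank lattices}, arXiv:2506.20843.

\bibitem[DJ]{DJ} J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of
buildings and their automorphism groups}, Invent.\ Math.\ 150 (2002).

\bibitem[FH]{FH} W.~Feit and G.~Higman, \emph{The nonexistence of certain
generalized polygons}, J.\ Algebra 1 (1964).

\bibitem[FGS]{FGS} F.~Fournier-Facio, M.~Gerasimova and P.~Spaas, \emph{Local
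Hilbert--Schmidt stability}, J.\ Algebra; arXiv:2307.13155.

\bibitem[Ga]{Ga} H.~Garland, \emph{$p$-adic curvature and the cohomology of
discrete subgroups of $p$-adic groups}, Ann.\ of Math.\ 97 (1973).

\bibitem[GT]{GT} L.~Gohla and A.~Thom, \emph{High-dimensional expansion and
soficity of groups}, arXiv:2403.09582.

\bibitem[GH]{GH} W.~T.~Gowers and O.~Hatami, \emph{Inverse and stability
theorems for approximate representations of finite groups}, Sb.\ Math.\ 208
(2017).

\bibitem[Gr]{Gr} M.~Gromov, \emph{Singularities, expanders and topology of
maps, Part 2}, Geom.\ Funct.\ Anal.\ 20 (2010).

\bibitem[ISW]{ISW} A.~Ioana, P.~Spaas and M.~Wiersma, \emph{Cohomological
obstructions to lifting properties for full C*-algebras of property (T)
groups}, Geom.\ Funct.\ Anal.\ 30 (2020).

\bibitem[Ku]{Ku} G.~Kun, \emph{On sofic approximations of Property (T)
groups}, arXiv:1606.04471.

\bibitem[LLM]{LLM} N.~Lazarovich, A.~Levit and Y.~Minsky, \emph{Surface groups
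are flexibly stable}, J.\ Eur.\ Math.\ Soc.\ 27 (2025).

\bibitem[LMM]{LMM} A.~Lubotzky, R.~Meshulam and S.~Mozes, \emph{Expansion of
building-like complexes}, Groups Geom.\ Dyn.\ 10 (2016).

\bibitem[LS]{LS} A.~Lubotzky and G.~Salomon, \emph{$\ZZ^2$ is flexibly stable
in the operator norm}, arXiv:2607.17578.

\bibitem[Op]{Op} I.~Oppenheim, \emph{Local spectral expansion approach to high
dimensional expanders, Part I}, Discrete Comput.\ Geom.\ 59 (2018).

\bibitem[Sh]{Sh} Y.~Shalom, \emph{Rigidity of commensurators and irreducible
lattices}, Invent.\ Math.\ 141 (2000).

\bibitem[Ti]{Ti} J.~Tits, \emph{Reductive groups over local fields}, Proc.\
Sympos.\ Pure Math.\ 33, Part 1, 1979.

\bibitem[Wa]{Wa} P.~S.~Wang, \emph{On isolated points in the dual spaces of
locally compact groups}, Math.\ Ann.\ 218 (1975).

\end{thebibliography}

\end{document}
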